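# Fréchet smooth norms and locally uniformly convex norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Banach space has an equivalent Fréchet smooth norm precisely when it is an Asplund space with an equivalent locally uniformly convex norm, and the norms having both properties are then dense. We also prove that every Asplund space admits $C^1$ partitions of unity, and that $C(K)$ has an equivalent locally uniformly convex norm for every descriptive compact space $K$.

## 1. Introduction

Haydon [10] proved that a Banach space whose dual norm is locally uniformly convex (LUR) has an equivalent LUR norm. Another proof was given by Martínez, Moltó, Orihuela and Troyanski [12]. The hypothesis makes the given norm Fréchet smooth, but it is much stronger than that: Talagrand [18] found a Fréchet smooth norm on $C[0,\omega_1]$, although no equivalent norm on this space has even a strictly convex dual. Whether Fréchet smoothness alone yields an LUR renorming is an old question (see [13, 15]). We answer it, and prove the converse for Asplund spaces.

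**Theorem A.** *For a real Banach space $X$ the following are equivalent.*

1. *$X$ has an equivalent Fréchet smooth norm.*
2. *$X$ is an Asplund space and has an equivalent LUR norm.*
3. *For every equivalent norm $\|\cdot\|$ on $X$ and every $\varepsilon>0$, there is a norm $|||\cdot|||$ which is both LUR and Fréchet smooth and satisfies $\|\cdot\|\le|||\cdot|||\le(1+\varepsilon)\|\cdot\|$.*

The equivalence of (1) and (2) was established for spaces of continuous functions on trees in [9]. The examples in that paper also show that (2) fails for some Asplund spaces, even ones with a $C^\infty$ bump function or a strictly convex dual norm. Statement (3) was known when the dual norm is LUR, by Haydon's theorem and the category argument of [2]. Hájek and Procházka [6] constructed norms that are both LUR and Fréchet smooth on further spaces, including $C[0,\alpha]$ for every ordinal $\alpha$. They recorded that the density of Fréchet smooth norms was unknown even there.

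Both conditions in (2) are three-space properties [3, 14], so we obtain the following.

**Corollary.** *If $Y$ is a closed subspace of $X$, and both $Y$ and $X/Y$ have equivalent Fréchet smooth norms, then so has $X$.*

Haydon deduced from his theorem that continuous functions on a space with LUR dual can be uniformly approximated by functions of class $C^1$. He noted that this was unknown for spaces with a Fréchet smooth norm or a $C^1$ bump function; the case of $C(K)$ spaces is in [5]. A space with such a norm or bump is necessarily Asplund [1, II.5.3], and it turns out that nothing more is needed.

**Theorem B.** *Every Asplund space has a Lipschitz bump function of class $C^1$ and admits $C^1$ partitions of unity. Consequently every continuous real function on it is a uniform limit of functions of class $C^1$.*

This settles the problem of the existence of smooth bump functions on Asplund spaces (see [1, 4]), as well as the $C^1$ case of [1, Problem VIII.1]. We prove nothing about higher orders of smoothness.

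The proof in [10] passes through a renorming of $C(K)$, for $K$ descriptive and subject to an additional fragmentability condition. It is asked there whether that condition can be dropped. It can.

**Theorem C.** *If $K$ is a descriptive compact space, then $C(K)$ has an equivalent, pointwise lower semicontinuous LUR norm.*

Raja [17] showed that the dual unit ball is weak\* descriptive when the dual norm is weak\* LUR. Since $X$ embeds in $C(B_{X^*})$, we get the other statement left open in [10].

**Corollary.** *A Banach space whose dual norm is weak\* LUR has an equivalent LUR norm.*

After some preliminaries, Section 3 gives a criterion for LUR renormability. Its proof uses recursively defined convex functions and Deville's lemma, as in [9, 10]. The principle behind it, that countably many discrete choices should locate each vector in a separable set, belongs to the nonlinear transfer theory of [13]. In Section 4 we apply the criterion to obtain (1)⇒(2) and Theorem C. The remaining sections are independent of these two. Section 5 prepares a way of partially smoothing convex functions on an Asplund space. We iterate it in Section 6 to finish the proof of Theorem A, and in Section 7 to prove Theorem B.

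## 2. Preliminaries

Banach spaces are real and nonzero, compact spaces are Hausdorff, and $B(x,r)$ is an open ball. For a convex function $g$ on $X$ put
$$\Delta g(x,y)=\tfrac12g(x)+\tfrac12g(y)-g\big(\tfrac12(x+y)\big)\ge0 .$$
We call $g$ an *LUR function* if $\inf\{\Delta g(x,y):\|y-x\|\ge r\}>0$ for all $x\in X$ and $r>0$. Since $\Delta g(x,x+th)$ is nondecreasing in $t\geq 0$, it is equivalent to require that every bounded sequence $(x_m)$ with $\Delta g(x,x_m)\to0$ converge to $x$. A norm is LUR if its square is an LUR function. Equivalently, $x_m\to x$ whenever $\|x_m\|$ and $\|\frac12(x+x_m)\|$ both tend to $\|x\|$.

Let $w(t)=\sqrt{1+t^2}$, a strictly increasing, strictly convex, 1-Lipschitz function on $[0,\infty)$. These properties give, for bounded $(x_m)$ and $g=w(\|\cdot-v\|)$,
$$\Delta g(x,x_m)\to0\ \Longrightarrow\ \|x_m-v\|\to\|x-v\|\ \text{ and }\ \|\tfrac12(x+x_m)-v\|\to\|x-v\|. \tag{2.1}$$
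In particular $w(\|\cdot\|)$ is an LUR function if the norm is LUR.

**Lemma 2.1.** *Let $g$ be an even, convex, Lipschitz LUR function. Suppose that $c>g(0)$ and that $\{g\le c\}$ is bounded. Then the Minkowski functional $|||\cdot|||$ of this set is an equivalent LUR norm. It is Fréchet smooth if $g$ is Fréchet differentiable, and it is lower semicontinuous for any vector topology for which $g$ is.*

*Proof.* We have $g=c$ on the new unit sphere. Suppose that $x$ and $x_m$ lie on this sphere and that $y_m=\frac12(x+x_m)$ satisfies $|||y_m|||\to1$. Comparing $y_m$ with $y_m/|||y_m|||$ gives $g(y_m)\to c$. Hence $\Delta g(x,x_m)\to0$ and $x_m\to x$.

A Fréchet differentiable convex function is of class $C^1$, and $g'(x)x\ge c-g(0)>0$ on the sphere. So the implicit function theorem gives smoothness. The last assertion holds because the new unit ball is closed in the topology concerned. ∎

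An indexed family of subsets of a metric space is *$r$-separated* if members with different indices are at distance at least $r$. It is *separated* if this holds for some $r>0$, and *$\sigma$-separated* if it is a countable union of separated subfamilies. Separated families are locally finite. If each member of a $\sigma$-separated family is replaced by a $\sigma$-separated family of its subsets, the result is again $\sigma$-separated. The next lemma is a classical argument of Montgomery and Stone.

**Lemma 2.2.** *Let $\mathcal P$ be a class of subsets of a metric space $M$, closed under taking subsets. Suppose that every nonempty subset of $M$ has a nonempty relatively open subset belonging to $\mathcal P$. Then $M$ has a $\sigma$-separated cover by members of $\mathcal P$.*

*Proof.* By transfinite recursion choose open sets $O_\xi$ covering $M$ such that each $E_\xi=O_\xi\setminus\bigcup_{\zeta<\xi}O_\zeta$ is in $\mathcal P$. The sets $E_{\xi,n}=\{x\in E_\xi:B(x,1/n)\subseteq O_\xi\}$ cover $M$, and for fixed $n$ they are $1/n$-separated. ∎

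We use the following standard facts, which can be found in [1, Chapter I] and [16].

- *Šmulyan's lemma.* If the norm is Fréchet smooth, its derivative $J:X\setminus\{0\}\to S_{X^*}$ is norm continuous. Moreover, for $y\ne0$ and $r>0$,
$$\sup\{f(y):f\in B_{X^*},\ \|f-J(y)\|\ge r\}<\|y\|.$$
- *Ekeland's principle.* A Fréchet differentiable function on a Banach space which is bounded below has derivatives of arbitrarily small norm.
- *The Namioka–Phelps theorem* [14]. If $X$ is Asplund, every nonempty bounded subset of $X^*$ has nonempty relatively weak\* open subsets of arbitrarily small diameter.

Finally, a family $\mathcal I$ of subsets of a topological space is *isolated* if each $N\in\mathcal I$ lies in an open set that meets no other member of $\mathcal I$. A compact space is *descriptive* if there are isolated families $\mathcal I_1,\mathcal I_2,\dots$ whose union is a *network*. This means that whenever $V$ is a neighbourhood of a point $t$, some member $N$ of the union satisfies $t\in N\subseteq V$.

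## 3. Construction of a locally uniformly convex norm

Let $X$ be a Banach space and $\Gamma$ a nonempty set. A *test* is a family $\varphi=(\varphi_\gamma)_{\gamma\in I}$, with $\emptyset\ne I\subseteq\Gamma$, of nonnegative convex functions on $X$ such that $\sup_\gamma\varphi_\gamma\le C(1+\|\cdot\|)$ for some constant $C$. The test *selects $\gamma$ at $x$* if
$$\varphi_\gamma(x)>\sup_{\beta\ne\gamma}\varphi_\beta(x),$$
where $\sup\emptyset=0$.

Suppose that to every finite $F\subseteq\Gamma$ we attach a nonempty countable set $D_F\subseteq X$ and a nonempty countable set $\mathcal T_F$ of tests, both increasing with $F$. A set $\Lambda\subseteq\Gamma$ is *$x$-saturated* if it contains every $\gamma$ selected at $x$ by a test in some $\mathcal T_F$ with $F\subseteq\Lambda$. We write $D_\Lambda$ for the union of the sets $D_F$ over finite $F\subseteq\Lambda$.

**Proposition 3.1.** *Suppose that $x\in\overline{D_\Lambda}$ whenever $x\in X$ and $\Lambda$ is $x$-saturated. Then $X$ has an equivalent LUR norm. If the given norm and all functions in the tests are lower semicontinuous for some vector topology, the new norm may be taken to be so too.*

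*Proof.* Enumerate $D_F$ as $(v_{F,n})_{n\ge1}$ and $\mathcal T_F$ as $(\varphi^{F,n})_{n\ge1}$, allowing repetitions. Multiplying each test by a positive constant, we may assume $C=1$. Put
$$w_{F,n}(x)=\frac{w(\|x-v_{F,n}\|)}{1+\|v_{F,n}\|}\le1+\|x\|.$$
There are convex functions $\Omega_F$, with $0\le\Omega_F\le1+\|\cdot\|$, satisfying
$$3\,\Omega_F=\sum_{n\ge1}2^{-n}w_{F,n}+\sum_{n,p\ge1}2^{-n-p}\,\Theta_{F,n,p},\qquad
\Theta_{F,n,p}=\sup_\gamma\big(\varphi^{F,n}_\gamma+p^{-1}\Omega_{F\cup\{\gamma\}}\big). \tag{3.1}$$
Indeed, start with all $\Omega_F=0$ and iterate these formulae. The iterates increase. The iteration preserves convexity, the bound $1+\|\cdot\|$ and, where relevant, lower semicontinuity. Suprema and sums of nonnegative terms commute with increasing limits, so the pointwise limits satisfy (3.1). Being convex with this bound, each $\Omega_F$ is Lipschitz.

We show that $\Omega_\emptyset$ is an LUR function. Fix $x$ and a bounded sequence $(x_m)$. Call $F$ *good* if $\Delta\Omega_F(x,x_m)\to0$, and suppose that $\emptyset$ is good.

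*Claim. If $F$ is good and a test in $\mathcal T_F$ selects $\gamma$ at $x$, then $F\cup\{\gamma\}$ is good.*

This is a case of Deville's lemma [1, VII.1.1]. Let the test be $\varphi^{F,n}$, and write $\theta_\beta=\varphi^{F,n}_\beta+p^{-1}\Omega_{F\cup\{\beta\}}$. Since $0\le\Omega_{F\cup\{\beta\}}(x)\le1+\|x\|$, we can fix $p$ so large that $\theta_\gamma(x)>\sup_{\beta\ne\gamma}\theta_\beta(x)$. By (3.1), the function $\Theta=\Theta_{F,n,p}=\sup_\beta\theta_\beta$ satisfies $\Delta\Theta(x,x_m)\to0$. Choose $\beta_m$ so that $\theta_{\beta_m}$ is within $1/m$ of $\Theta$ at the point $\frac12(x+x_m)$. Then
$$\Delta\Theta(x,x_m)+\tfrac1m\ \ge\ \tfrac12\big(\Theta(x)-\theta_{\beta_m}(x)\big)+\Delta\theta_{\beta_m}(x,x_m).$$
Both terms on the right are nonnegative, so both tend to zero. The first forces $\beta_m=\gamma$ for large $m$. The second then gives $\Delta\Omega_{F\cup\{\gamma\}}(x,x_m)\to0$, proving the claim.

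Now construct good sets $\emptyset=F_0\subseteq F_1\subseteq\cdots$ as follows. At step $s$ we consider one test from $\mathcal T_{F_s}$ and adjoin the element it selects at $x$, if there is one. The sets $\mathcal T_{F_s}$ are countable and increasing, so a diagonal enumeration ensures that every test in their union is eventually considered. Then $\Lambda=\bigcup_sF_s$ is $x$-saturated.

Each $v\in D_\Lambda$ lies in $D_F$ for a good $F$. By (3.1) and (2.1), $\|x_m-v\|\to\|x-v\|$, and hence $\limsup\|x_m-x\|\le2\|x-v\|$. As $x\in\overline{D_\Lambda}$, it follows that $x_m\to x$.

To finish, apply Lemma 2.1 to $g(x)=\Omega_\emptyset(x)+\Omega_\emptyset(-x)+\|x\|$. ∎

## 4. Fréchet smooth norms and descriptive compact spaces

**Theorem 4.1.** *A Banach space with a Fréchet smooth norm has an equivalent LUR norm.*

*Proof.* By Lemma 2.2, the sphere $S_{X^*}$ has a cover $\Gamma=\bigcup_k\Gamma_k$ by nonempty sets of diameter at most $\frac14$, with each $\Gamma_k$ nonempty and separated in norm. For $N\in\Gamma$ choose $z_N\in S_X$ such that $f(z_N)\ge\frac12$ for all $f\in N$.

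Let $D_F$ be the rational linear span of $\{z_N:N\in F\}$, so that $D_\emptyset=\{0\}$. Let $\mathcal T_F$ contain, for each $v\in D_F$ and each $k$, the test
$$\varphi_N(x)=\sup_{f\in N}\big(f(x-v)\big)^+\qquad(N\in\Gamma_k).$$

Let $\Lambda$ be $x$-saturated, and suppose that $x$ is not in the closed subspace $V=\overline{D_\Lambda}$. Given $v\in D_\Lambda$, choose $k$ and $N\in\Gamma_k$ with $J(x-v)\in N$. Then $\varphi_N(x)=\|x-v\|$. The other members of $\Gamma_k$ are at a fixed positive distance from $J(x-v)$, so by Šmulyan's lemma the test selects $N$ at $x$. Thus $N\in\Lambda$ and $z_N\in V$. It follows that
$$\big\|J(x-v)|_V\big\|\ge\tfrac12 .$$
By continuity of $J$, this inequality holds for all $v\in V$. But $-J(x-v)|_V$ is the derivative of the nonnegative function $v\mapsto\|x-v\|$ on the Banach space $V$, so we have contradicted Ekeland's principle.

Hence $x\in V$, and Proposition 3.1 applies. ∎

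Since a space with a Fréchet smooth norm is Asplund, this proves (1)⇒(2) in Theorem A.

Now let $K$ be descriptive, with network $\bigcup_i\mathcal I_i$ as in Section 2. For $N\in\mathcal I_i$ choose an open set $U_{i,N}\supseteq N$ meeting no other member of $\mathcal I_i$, and put $O_i=\bigcup_{N\in\mathcal I_i}U_{i,N}$. Let $\mathcal Q$ be the countable family consisting of $K$ and all finite intersections of the closed sets $K\setminus O_i$.

The following is a variant of [10, Lemma 3.3]. Its advantage is that a single point works for all neighbourhoods, which will remove the need for uniform continuity.

**Lemma 4.2.** *Every nonempty closed set $H\subseteq K$ contains a point $t$ with the following property. For each neighbourhood $V$ of $t$ there are an index $i$, a set $P\in\mathcal Q$ and a finite $\mathcal N\subseteq\mathcal I_i$ such that:*

- *(a) $t\in N_0\subseteq V$ for some $N_0\in\mathcal N$;*
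- *(b) $\overline N$ meets $H\cap P$ for every $N\in\mathcal N$;*
- *(c) the closure $R$ of $\bigcup(\mathcal I_i\setminus\mathcal N)$ does not meet $H\cap P$.*

*Proof.* Put $P_1=K$. Let $P_{i+1}=P_i\setminus O_i$ if this set meets $H$, and $P_{i+1}=P_i$ otherwise. By compactness there is a point $t\in H\cap\bigcap_iP_i$.

Given $V$, choose $i$ and $N_0\in\mathcal I_i$ with $t\in N_0\subseteq V$, and put $P=P_i$. Since $t\in O_i\cap P_{i+1}$, the second alternative occurred at step $i$, so $H\cap P\subseteq O_i$. Thus $H\cap P$ is covered by the sets $U_{i,N}$ with $N$ in some finite $\mathcal N'\subseteq\mathcal I_i$. The closure of $\bigcup(\mathcal I_i\setminus\mathcal N')$ misses these open sets, and hence misses $H\cap P$. We take $\mathcal N$ to consist of those $N\in\mathcal N'$ whose closures meet $H\cap P$. ∎

*Proof of Theorem C.* Let $\Gamma_{i,n}$ be the set of $n$-element subsets of $\mathcal I_i$, and let $\Gamma=\bigcup_{i,n\geq1}\Gamma_{i,n}$. Whenever members $M,N$ of the network have disjoint closures, fix $u_{M,N}\in C(K)$ equal to $0$ on $M$ and to $1$ on $N$. For finite $F\subseteq\Gamma$, let $D_F$ be the algebra over $\mathbb Q$ generated by $1$ and the functions $u_{M,N}$ with $M,N\in\bigcup F$.

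The set $\mathcal T_F$ contains one test for each choice of a nonempty $\Gamma_{i,n}$, a set $P\in\mathcal Q$, a function $g\in D_F$ and an integer $q$. With $L=P\cap\{g\le1\}$, this test is
$$\varphi_{\mathcal N}(f)=\sum_{N\in\mathcal N}\ \sup_{s\in L\cap\overline N}|f(s)-q|\qquad(\mathcal N\in\Gamma_{i,n}).$$
These functions are convex and pointwise lower semicontinuous, and are bounded by $n(|q|+\|f\|_\infty)$.

Let $\Lambda$ be $f$-saturated. Then $\overline{D_\Lambda}$ is a closed unital subalgebra of $C(K)$. Call two points of $K$ equivalent if no member of $D_\Lambda$ distinguishes them. By the Stone–Weierstrass theorem and Proposition 3.1, it is enough to show that $f$ is constant on each equivalence class $E$. Suppose instead that
$$\min_Ef<c_1<c_2<\max_Ef .$$

Apply Lemma 4.2 to the set $H$ where $f|_E$ attains its maximum, with $V=\{f>c_2\}$. This gives $t,i,P,\mathcal N,N_0$ and $R$. Take an integer $q<-\|f\|_\infty$ and put $b=\max_Ef-q>0$. By (c), the compact set
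$$C=\{s\in P\cap R:f(s)-q\ge b\}$$
is disjoint from $E$. Each point of $C$ is distinguished from $E$ by a member of $D_\Lambda$. Taking a multiple of a finite sum of squares, we find a member of $\overline{D_\Lambda}$ which vanishes on $E$ and exceeds $2$ on $C$. Hence there is $g\in D_\Lambda$ with $g\le1$ on $E$ and $g>1$ on $C$.

Put $L=P\cap\{g\le1\}$. Then $L\supseteq H\cap P$ and $L\cap C=\emptyset$. By (b), the supremum of $|f-q|$ on $L\cap\overline N$ is at least $b$ for every $N\in\mathcal N$. For every other $N\in\mathcal I_i$ it is at most $b'=\sup_{L\cap R}|f-q|$, and $b'<b$ by compactness. Let $n=\#\mathcal N$. Passing from $\mathcal N$ to any other member of $\Gamma_{i,n}$ therefore lowers $\varphi_{\mathcal N}(f)$ by at least $b-b'$. So the test selects $\mathcal N$ at $f$, and $\mathcal N\in\Lambda$.

We have found $N_0\in\bigcup\Lambda$ which meets $E$ and on which $f>c_2$. The same argument, using the minimum of $f|_E$ and an integer $q>\|f\|_\infty$, gives $M_0\in\bigcup\Lambda$ which meets $E$ and on which $f<c_1$. These two sets have disjoint closures. So $u_{M_0,N_0}$ belongs to $D_\Lambda$ and is not constant on $E$, a contradiction. ∎

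## 5. Minorants of convex functions

We shall smooth a convex function by covering it with almost affine minorants, raising these slightly, and taking a smooth maximum. The first lemma supplies the minorants. Its argument is familiar from the selection theorem of Jayne and Rogers [11].

**Lemma 5.1.** *Let $a$ be a convex Lipschitz function on an Asplund space $X$, and let $\varepsilon>0$. Then $X$ has a $\sigma$-separated cover by sets $A$, for each of which there are $q\in X^*$ and subgradients $p_y\in\partial a(y)$ $(y\in A)$ with $\|p_y-q\|\le\varepsilon$.*

*Proof.* We verify the hypothesis of Lemma 2.2. Let $E\subseteq X$ be nonempty, and let $B$ be the closed ball of radius $\operatorname{Lip}a$ in $X^*$, with the weak\* topology. The graph of $\partial a$ over $E$ is closed in $E\times B$ and projects onto $E$. By compactness of $B$ and Zorn's lemma, it contains a minimal closed set $T$ that projects onto $E$.

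Let $T'$ be the projection of $T$ in $B$. Choose a weak\* open set $W$ such that $W\cap T'$ is nonempty and has diameter at most $\varepsilon$. The projection of $T\setminus(E\times W)$ in $E$ is closed because $B$ is compact, and it is a proper subset by minimality. Its complement $A$ is nonempty and relatively open in $E$, and $\partial a(y)$ meets $W\cap T'$ for every $y\in A$. Take any $q\in W\cap T'$. ∎

For a nonempty subset $A'$ of such a set $A$, define the *minorant*
$$v(x)=\sup_{y\in A'}\big(a(y)+p_y(x-y)\big).$$
This function is convex, and
$$v\le a,\qquad v=a\ \text{on }A',\qquad \operatorname{Lip}v\le\operatorname{Lip}a,\qquad\operatorname{Lip}(v-q)\le\varepsilon. \tag{5.1}$$

The second lemma supplies the smooth maximum. Making a supremum locally finite by perturbations that tend to zero, and then applying the implicit function theorem, is a device of Talagrand [18] and Haydon [8]. Put $\theta(s)=(s^+)^3$.

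**Lemma 5.2.** *Let $e_i$ $(i\in I)$ be nonnegative $L$-Lipschitz functions on a Banach space $X$. Let $c_i>0$, and put $V_i=\{e_i<2c_i\}$. Assume that:*

- *(a) every point of $X$ is a zero of some $e_i$;*
- *(b) for each $\delta>0$, the family $(V_i:c_i\ge\delta)$ is locally finite.*

*Then for each $x$ there is a unique $u(x)>0$ with*
$$\sum_{i\in I}\theta\Big(2-\frac{e_i(x)+u(x)}{c_i}\Big)=1,$$
*and the function $u$ is $L$-Lipschitz.*

*Near any given $x$ we have $u=\Phi((e_i)_{i\in F})$, where $F$ is finite and $\Phi:\mathbb R^F\to\mathbb R$ is of class $C^2$. The partial derivatives of $\Phi$ are everywhere nonpositive with sum $-1$. If $\lambda_i$ is the value of $-\partial_i\Phi$ at $(e_j(x))_{j\in F}$, then $\lambda_i>0$ implies $x\in V_i$ and $u(x)<2c_i$.*

*Proof.* For $t>0$ let $S(x,t)=\sum_i\theta\big(2-(e_i(x)+t)/c_i\big)$. The $i$th term vanishes unless $x\in V_i$ and $c_i>t/2$. So by (b) the sum is locally finite on $X\times(0,\infty)$. As a function of $t$, it is continuous, nonincreasing, strictly decreasing where positive, and eventually zero. It is at least $1$ at $t=c_i$ if $e_i(x)=0$. This gives existence and uniqueness of $u(x)$.

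Given $x$, choose a neighbourhood $O$ of $x$ and a finite set $F$ such that only terms indexed by $F$ can be nonzero on $O\times(u(x)/2,\infty)$. For each $s\in\mathbb R^F$ the equation
$$\sum_{i\in F}\theta\big(2-(s_i+t)/c_i\big)=1$$
has a unique real solution $t=\Phi(s)$. By the implicit function theorem $\Phi$ is of class $C^2$, with
$$-\partial_i\Phi=\frac{c_i^{-1}\theta'(2-(s_i+t)/c_i)}{\sum_{j\in F}c_j^{-1}\theta'(2-(s_j+t)/c_j)} .$$
The function $\Phi((e_i)_{i\in F})$ is continuous and equals $u(x)$ at $x$. It therefore exceeds $u(x)/2$ near $x$, and so agrees with $u$ there.

The formula for $\partial_i\Phi$ gives the assertions about the derivatives. It also shows that $\Phi$ is 1-Lipschitz for the maximum norm. Hence $u$ is locally, and thus globally, $L$-Lipschitz. ∎

## 6. Smoothing a locally uniformly convex norm

For a convex Lipschitz function $g$ put
$$m_g(x,t)=\sup_{\|h\|\le1}\frac{g(x+th)+g(x-th)-2g(x)}t,\qquad\rho_g(x)=\lim_{t\downarrow0}m_g(x,t).$$
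The quantity $m_g(x,t)$ is continuous in $x$ and nondecreasing in $t$. The quantity $\rho_g(x)$ is subadditive and positively homogeneous in $g$, and is at most $2\operatorname{Lip}g$. It vanishes exactly when $g$ is Fréchet differentiable at $x$ [16, Proposition 1.23].

By a *gauge* we mean a function $\eta:X\to(0,\infty)$ that is locally bounded away from zero.

**Lemma 6.1.** *If $\rho_g<\varepsilon$ everywhere, there is a gauge $\eta$ such that $\rho_G<\varepsilon$ everywhere for each convex Lipschitz $G$ with $g\le G\le g+\eta$.*

*Proof.* The open sets $U_n=\{x:m_g(x,1/n)<\varepsilon-1/n\}$ increase and cover $X$. Let $n(x)$ be the least $n$ with $x\in U_n$, and put
$$\eta(y)=\inf\big\{\tfrac12n(x)^{-2}:x\in X,\ \|x-y\|\le1/n(x)\big\}.$$
Given $y_0$, choose $k$ with $B(y_0,2/k)\subseteq U_k$. If $y\in B(y_0,1/k)$, every $x$ occurring in this infimum has $n(x)\le k$; otherwise $\|x-y\|<1/k$, and then $x\in U_k$ after all. So $\eta$ is a gauge.

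If $g\le G\le g+\eta$ and $n=n(x)$, then $m_G(x,1/n)\le m_g(x,1/n)+1/n<\varepsilon$. ∎

**Lemma 6.2.** *Let $g$ be a convex, 1-Lipschitz LUR function on an Asplund space $X$, let $\eta$ be a gauge, and let $\varepsilon>0$. There is a convex 1-Lipschitz function $G$ with $g\le G\le g+\eta$ and $\rho_G\le2\varepsilon$ everywhere.*

*Proof.* Apply Lemma 5.1 to $g$, and write the cover as $\bigcup_k\mathcal A_k$ with $\mathcal A_k$ being $r_k$-separated. Consider indices $i=(k,A,m,n)$, where $A\in\mathcal A_k$, $m$ and $n$ are positive integers, and $3/m\le r_k$. Let $A_i$ be the set of $y\in A$ such that
$$\eta\ge1/n\ \text{ on }B(y,1/m),\qquad 2\Delta g(y,x)\ge1/n\ \text{ whenever }\|x-y\|\ge1/m .$$
These sets cover $X$, because $\eta$ is a gauge and $g$ is LUR. Discard the empty ones. Let $v_i$ be the minorant of $g$ associated with $A_i$, and put
$$e_i=g-v_i,\qquad c_i=\frac1{2(k+m+n)} .$$
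The functions $e_i$ are nonnegative and 2-Lipschitz, and they satisfy (a) of Lemma 5.2.

Suppose that $x\in V_i$. The subgradient inequality at $\frac12(x+y)$ gives, for a suitable $y\in A_i$,
$$2\Delta g(y,x)\le g(x)-g(y)-p_y(x-y)<2c_i<1/n .$$
Hence $\|x-y\|<1/m$ and $\eta(x)>2c_i$. In particular, for fixed $(k,m,n)$ the sets $V_i$ are $1/m$-separated. Only finitely many triples $(k,m,n)$ have $c_i\ge\delta$, so (b) holds too.

Let $u$ be given by Lemma 5.2, and put $G=g+u$. For each $x$ there is $i$ with $x\in V_i$ and $u(x)<2c_i$. Thus $g<G<g+\eta$.

The epigraph of $G$ is
$$\Big\{(x,t):\sum_i\theta\Big(2+\frac{v_i(x)-t}{c_i}\Big)\le1\Big\}.$$
Indeed, for $t>g(x)$ the sum is $S(x,t-g(x))$, while for $t\le g(x)$ one of its terms is at least $8$. Each term is a convex function of $(x,t)$, so $G$ is convex.

Since the partial derivatives of $\Phi$ sum to $-1$, near any $x$ we have
$$G=g+\Phi((g-v_i)_{i\in F})=\Phi((-v_i)_{i\in F}).$$
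Therefore $G$ is 1-Lipschitz, and
$$G(x+h)-G(x)=\sum_{i\in F}\lambda_i\big(v_i(x+h)-v_i(x)\big)+o(\|h\|).$$
By (5.1), each $v_i$ differs from a linear functional by an $\varepsilon$-Lipschitz function. Hence $\rho_G(x)\le2\varepsilon$. ∎

*Proof of Theorem A.* The implication (3)⇒(1) is trivial, and (1)⇒(2) was proved in Section 4. Assume (2). If $|\cdot|$ is an LUR norm, so is $(\|\cdot\|^2+\delta|\cdot|^2)^{1/2}$ for each $\delta>0$. In proving (3) we may therefore suppose that $\|\cdot\|$ is itself LUR.

Put $g_0=w(\|\cdot\|)$, and let $\eta_0$ be a constant in $(0,\sqrt2-1)$. Set $\varepsilon_n=2^{-n}$, $\mu_0=1$ and $\mu_n=\varepsilon_1\cdots\varepsilon_n$. We construct convex 1-Lipschitz functions $g_n$ and gauges $\eta_n$ such that $g_n-\mu_ng_0$ is convex. In particular each $g_n$ will be LUR.

Given $g_{n-1}$ and $\eta_{n-1}$, apply Lemma 6.2 to $g_{n-1}$, $\frac12\eta_{n-1}$ and $\varepsilon_n$, obtaining $G$. Put
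$$g_n=(1-\varepsilon_n)G+\varepsilon_ng_{n-1}.$$
Then $g_n-\mu_ng_0$ is convex, $g_{n-1}\le g_n\le g_{n-1}+\frac12\eta_{n-1}$, and $\rho_{g_n}\le4\varepsilon_n<5\varepsilon_n$. Let $\eta_n$ be a gauge given by Lemma 6.1 for $g_n$ and $5\varepsilon_n$, decreased so that
$$\eta_n\le\min\{\tfrac12\eta_{n-1},\ \mu_n/n\}.$$

The limit $g=\lim g_n$ is convex and 1-Lipschitz, and $g_n\le g\le g_n+\eta_n$ for every $n$. Hence $\rho_g<5\varepsilon_n$ for all $n\geq1$, so $g$ is Fréchet differentiable everywhere. Moreover, as in the category argument of [2],
$$\Delta g\ge\Delta g_n-\mu_n/n\ge\mu_n(\Delta g_0-1/n)\qquad(n\ge1).$$
Since $g_0$ is LUR, this shows that $g$ is LUR.

Replacing $g(x)$ by $\frac12(g(x)+g(-x))$ makes $g$ even and preserves these two properties, as well as the inequalities $g_0\le g\le g_0+\eta_0$. By Lemma 2.1, the set $\{g\le\sqrt2\}$ is the unit ball of a norm that is both LUR and Fréchet smooth. This set lies in $B_X$ and contains $((\sqrt2-\eta_0)^2-1)^{1/2}B_X$. Taking $\eta_0$ small gives (3). ∎

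## 7. Bump functions and partitions of unity

In Lemma 6.2, local uniform convexity served to confine each raised minorant to a small set. Without it we need cut-off functions. These need not be smooth, since their roughness can be removed at the next stage of the iteration. By a *d.c. function* we mean a difference of two convex Lipschitz functions on $X$.

**Lemma 7.1.** *Let $X$ be any Banach space and let $r>0$. There is a family $(d_j)$ of nonnegative d.c. functions whose zero sets cover $X$, such that the open sets $W_j=\{d_j<1\}$ have diameter at most $4r$ and form a $\sigma$-separated family.*

*Proof.* Well-order $X$ as $(y_\xi)_{\xi<\kappa}$. For $\xi\le\kappa$ let $\sigma_\xi(x)$ be the distance from $x$ to the span of $\{y_\zeta:\zeta<\xi\}$. The functions $\sigma_\xi$ are convex and 1-Lipschitz, and they decrease with $\xi$ from $\sigma_0=\|\cdot\|$ to $\sigma_\kappa=0$.

An index $j$ consists of integers $n\ge1/r$ and $k\ge0$, rationals $q_1,\dots,q_k$, and ordinals $\kappa>\xi_1>\dots>\xi_k$. Put $z_0=0$ and $z_l=\sum_{s\le l}q_sy_{\xi_s}$, and define
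$$\frac{d_j(x)}n=\big(\|x-z_k\|-r\big)^++\sum_{l=1}^k\Big[\Big(\sigma_{\xi_l+1}(x-z_{l-1})-r+\frac3n\Big)^++\big(r-\sigma_{\xi_l}(x-z_{l-1})\big)^+\Big].$$
This is a d.c. function, because $(r-\sigma)^+=\max\{r,\sigma\}-\sigma$. Also $W_j\subseteq B(z_k,2r)$.

To see that the zero sets cover $X$, fix $x$. If $\|x\|<r$, take $k=0$. Otherwise, the least $\xi$ with $\sigma_\xi(x)<r$ is neither zero nor a limit ordinal; write it as $\xi_1+1$. Then $\sigma_{\xi_1+1}(x)<r\le\sigma_{\xi_1}(x)$, and there is a rational $q_1$ with $\sigma_{\xi_1}(x-q_1y_{\xi_1})<r$. If $\|x-z_1\|\ge r$, repeat the argument with $x-z_1$, obtaining $\xi_2<\xi_1$ and $q_2$, and so on. The ordinals decrease, so the process stops with $\|x-z_k\|<r$. For sufficiently large $n$ we then have $d_j(x)=0$.

Finally, let $j\ne j'$ have the same $n,k,q_1,\dots,q_k$. Let $l$ be the first place at which their ordinals differ, say $\xi_l<\xi'_l$. They share the vector $z=z_{l-1}$. For $x\in W_j$ and $x'\in W_{j'}$,
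$$\sigma_{\xi'_l}(x-z)\le\sigma_{\xi_l+1}(x-z)<r-\frac2n,\qquad\sigma_{\xi'_l}(x'-z)>r-\frac1n .$$
Hence $\|x-x'\|>1/n$. There are only countably many choices of $(n,k,q_1,\dots,q_k)$, so the family is $\sigma$-separated. ∎

We say that a function $h$ has *type $(\alpha,\beta)$ at $x$* if, on some neighbourhood of $x$,
$$h=p+a-b,$$
where $p\in X^*$ and $a,b$ are convex functions on $X$ with $\operatorname{Lip}a<\alpha$ and $\operatorname{Lip}b<\beta$. We say that $h$ has *type $(\alpha,\beta)$* if this holds at every point. A function is *negligible at $x$* if it has type $(\delta,\delta)$ at $x$ for every $\delta>0$. Type $(\alpha,\beta)$ at $x$ is preserved by taking convex combinations and by adding functions negligible at $x$.

The next lemma is a quantitative form of Hartman's observation on compositions of d.c. functions [7].

**Lemma 7.2.** *Let $e_1,\dots,e_m$ be d.c. functions, put $e=(e_1,\dots,e_m)$, and let $\Phi:\mathbb R^m\to\mathbb R$ be of class $C^2$. Then $\Phi\circ e-\sum_i\partial_i\Phi(e(x))\,e_i$ is negligible at $x$.*

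*Proof.* The function has the form $\Psi\circ g$, where $g=(g_1,\dots,g_{2m})$ has convex Lipschitz coordinates, and $\Psi$ is of class $C^2$ with zero gradient at $s^0=g(x)$. Given $\tau>0$, put
$$\Psi_1(s)=M\sum_i(s_i-s^0_i)^2+\tau\sum_is_i .$$
Choose $M$ large, and then a sufficiently small ball about $s^0$. On that ball both $\Psi_1$ and $\Psi+\Psi_1$ are convex, with all partial derivatives in $[0,2\tau]$.

Their compositions with $g$ are therefore convex on a ball $B$ about $x$, with Lipschitz constant at most $L=2\tau\sum_i\operatorname{Lip}g_i$. A convex $L$-Lipschitz function $a$ on $B$ extends to such a function on $X$ by the formula $\inf_{y\in B}(a(y)+L\|\cdot-y\|)$. Since $\tau$ is arbitrary, the lemma follows. ∎

**Lemma 7.3.** *Let $X$ be Asplund, let $h$ have type $(\alpha,\beta)$, and let $0<\delta\le\alpha$. There is a function $u$, with $0<u<\delta$ and $\operatorname{Lip}u\le3\alpha$, such that $h+u$ has type $(\delta,\beta+\delta)$.*

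*Proof.* Put $\varepsilon=\delta/2$. By Lemma 2.2, $X$ has a $\sigma$-separated cover by nonempty sets $A$ such that, at all points within some positive distance of $A$, there is a single representation
$$h=p_A+a_A-b_A,\qquad\operatorname{Lip}a_A<\alpha,\quad\operatorname{Lip}b_A<\beta, \tag{7.1}$$
with $p_A\in X^*$ and $a_A,b_A$ convex. Subdivide each $A$ by the cover that Lemma 5.1 provides for $a_A$. We may then assume, in addition, that there are a convex function $v_A$ and a functional $q_A$ satisfying (5.1) for $a_A$ and $A$.

Split the cover into families $\mathcal A_k$ $(k\ge1)$, with associated numbers $r_k>0$, so that $\mathcal A_k$ is $5r_k$-separated and (7.1) holds within distance $5r_k$ of each $A\in\mathcal A_k$. For each $k$ take the family given by Lemma 7.1 with $r=r_k$, and split its indices into sets $J_{k,n}$ $(n\ge1)$ over each of which $(W_j)$ is separated.

Let $I$ consist of the triples $i=(k,n,j)$, with $j\in J_{k,n}$, for which the zero set of $d_j$ meets some $A\in\mathcal A_k$. This $A$ is unique, and (7.1) holds throughout $W_j$. Choose $\kappa_i>0$ so small that $\kappa_id_j=s_i-t_i$, where $s_i$ and $t_i$ are convex with Lipschitz constants less than $\varepsilon$. Put
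$$e_i=a_A-v_A+\kappa_id_j,\qquad c_i=\tfrac12\min\Big\{\kappa_i,\ \delta,\ \frac1{k+n}\Big\}.$$
Then $e_i\ge0$ and $\operatorname{Lip}e_i\le2\alpha+2\varepsilon\le3\alpha$. Every point lies in some $A\in\mathcal A_k$ and is a zero of some $d_j$ from the $k$th family, so (a) of Lemma 5.2 holds. We have $V_i\subseteq W_j$, and a positive lower bound on $c_i$ leaves only finitely many pairs $(k,n)$, so (b) holds. The resulting function $u$ satisfies $0<u<\delta$ and $\operatorname{Lip}u\le3\alpha$.

Fix $x$. By Lemmas 5.2 and 7.2, near $x$ the function $h+u$ is the sum of a convex combination $\sum_i\lambda_i(h-e_i)$ and a function negligible at $x$. If $\lambda_i>0$, then $x$ lies in the open set $W_j$, on which
$$h-e_i=(p_A+q_A)+(v_A-q_A+t_i)-(b_A+s_i).$$
The last two brackets are convex, with Lipschitz constants less than $2\varepsilon$ and $\beta+\varepsilon$ respectively. So each such $h-e_i$ has type $(\delta,\beta+\delta)$ at $x$, and hence so has $h+u$. ∎

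**Proposition 7.4.** *On an Asplund space, every d.c. function is a uniform limit of Lipschitz functions of class $C^1$.*

*Proof.* Let $h_0$ be a d.c. function and let $\eta>0$. Choose $\alpha_0$ such that $h_0$ has type $(\alpha_0,\alpha_0)$, and put $\alpha_n=2^{-n}\alpha_0$.

Suppose that $h_n$ has type $(\alpha_n,\alpha_n)$, and let $\delta=\min\{\alpha_n/4,\,2^{-n-1}\eta\}$. Lemma 7.3 gives $u$ such that $-h_n-u$ has type $(\alpha_n+\delta,\delta)$. A second application gives $u'$ such that $-h_n-u+u'$ has type $(\delta,2\delta)$. Then $h_{n+1}=h_n+u-u'$ has type $(\alpha_{n+1},\alpha_{n+1})$, and
$$|h_{n+1}-h_n|\le2^{-n-1}\eta,\qquad\operatorname{Lip}(h_{n+1}-h_n)\le3\alpha_n+3(\alpha_n+\delta)\le7\alpha_n .$$
The limit $h=\lim h_n$ satisfies $|h-h_0|\le\eta$ and $\operatorname{Lip}(h-h_n)\le14\alpha_n$. In particular $h$ is Lipschitz.

Fix $x$. For each $n$ there is $p_n\in X^*$ such that $h-p_n$ is $16\alpha_n$-Lipschitz on a neighbourhood of $x$. It follows that $\|p_n-p_m\|\le16(\alpha_n+\alpha_m)$, so $(p_n)$ converges to some $p$. The function $h-p$ has arbitrarily small Lipschitz constant on suitable neighbourhoods of $x$. Hence $h$ is Fréchet differentiable at $x$, with $h'(x)=p$. As this holds at every point, the same Lipschitz estimate shows that $h'$ is continuous. ∎

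*Proof of Theorem B.* Take together the families given by Lemma 7.1 for $r=1,\frac12,\frac13,\dots$. By Proposition 7.4, for each $j$ there is a Lipschitz function $h_j$ of class $C^1$ with $|h_j-d_j|\le\frac14$. Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac58,\infty)$, and put $\psi_j=\chi\circ h_j$.

Each $\psi_j$ is Lipschitz and of class $C^1$. Its support lies in $W_j$, and it equals $1$ on a neighbourhood of the zero set of $d_j$. In particular, any nonzero $\psi_j$ is a bump function of the required kind.

Given an open cover of $X$, retain only those $j$ for which $W_j$ lies in a member of the cover. The corresponding zero sets still cover $X$. Split the retained indices into disjoint sets $J_1,J_2,\dots$ over each of which $(W_j)$ is separated, and put $\Psi_n=\sum_{j\in J_n}\psi_j$. The functions $\Psi_n$ are of class $C^1$ and take values in $[0,1]$, and every point has a neighbourhood on which one of them is identically $1$. Hence the functions
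$$\psi_j\prod_{l<n}(1-\Psi_l)\qquad(n\ge1,\ j\in J_n)$$
form a locally finite $C^1$ partition of unity subordinate to the cover.

Finally, let $f$ be continuous and let $\varepsilon>0$. Take such a partition $(\phi_i)$, subordinate to a cover by open sets on which $f$ oscillates by less than $\varepsilon$. Discard the zero functions and choose $x_i$ with $\phi_i(x_i)>0$. Then $\sum_if(x_i)\phi_i$ is of class $C^1$ and lies uniformly within $\varepsilon$ of $f$. ∎
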